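# Desingularization of subanalytic sets and Cartan's theorems for subanalytic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a subanalytic submanifold of a real analytic manifold $V$. We show that $M$ is the interior of an analytic manifold with corners $N$ such that the inclusion of $M$ extends to a proper analytic mapping $N\to V$. It follows that every closed subanalytic set has a global smoothing that is a trivial covering over its entire smooth part. (Bierstone and Parusiński expected this to be false.) We also prove that the analytic, globally subanalytic functions on a globally subanalytic submanifold of $\mathbb R^n$ form a Noetherian ring, satisfy Cartan's Theorems A and B, and extend from closed submanifolds. The proofs rest on a description of the Taylor expansions of a subanalytic function that is uniform in the centre.

## 1. Introduction

Let $g:U\to\mathbb R$ be analytic on an open subset of $\mathbb R^n$, with graph subanalytic in $\mathbb R^n\times\mathbb P^1$. Bierstone [B] showed that the boundary points across which $g$ cannot be continued form a subanalytic set $\Sigma$, and that $g$ continues subanalytically across the rest of $\partial U$. At the points of $\Sigma$, we can hope to continue $g$ only after changing the boundary. This suggests two questions:

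(1.1) Can $\Sigma$ be eliminated by a proper modification of $\overline U$ that leaves $U$ untouched? More generally, can a subanalytic set be desingularized without modifying any of its smooth points?

(1.2) Do analytic, globally subanalytic functions behave like analytic functions on a compact manifold? Do they form a Noetherian ring, extend from closed submanifolds, and satisfy Cartan's Theorems A and B?

We will answer both questions affirmatively.

Manifolds are real analytic, of pure dimension and countable at infinity. A *manifold with corners* is modelled on open subsets of $[0,\infty)^j\times\mathbb R^{d-j}$; a function on it is analytic if it locally extends analytically across the boundary. A closed subset is a *transverse submanifold* if, in suitable charts, it is the zero set of some of the last $d-j$ coordinates. A *subanalytic submanifold* of $V$ is a locally closed analytic submanifold that is subanalytic in $V$.

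**Theorem 1.3.** *Let $M$ be a subanalytic submanifold of a manifold $V$. Then there are a manifold with corners $N$ and a proper analytic mapping $\pi:N\to V$ that restricts to an isomorphism of the interior of $N$ onto $M$.*

*If $M_1\subset M$ is a second subanalytic submanifold of $V$, closed in $M$, then we can require that the closure of $M_1$ in $N$ be a transverse submanifold.*

Taking for $M$ the graph of $g$, we get:

**Corollary 1.4.** *Let $g:U\to\mathbb R$ be as above. Then $U$ is the interior of a manifold with corners $N$ such that the inclusion of $U$ extends to a proper analytic mapping $N\to\mathbb R^n$, and $g$ extends to an analytic mapping $N\to\mathbb P^1$.*

The semialgebraic analogue of Theorem 1.3 follows from the Artin–Mazur theorem and resolution of singularities (see [S]). A subanalytic set, however, need not lie in an analytic set of the same dimension, even locally. Hironaka's uniformization and rectilinearization theorems [H], [BM1] use local blowings-up, which may modify smooth points. Bierstone and Parusiński [BP, Theorems 1.1, 1.2] constructed global smoothings that are coverings outside some subset of smaller dimension. They stated their belief that this subset cannot in general be taken to be the singular locus. In fact, it can:

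**Corollary 1.5.** *Let $X$ be a closed subanalytic subset of $V$, where $\dim X=k$ and $\dim V=n$. Let $\operatorname{Reg}X$ be the set of points near which $X$ is a $k$-dimensional submanifold, and let $\operatorname{Sing}X=X\setminus\operatorname{Reg}X$.*

(1) *There are a $k$-dimensional manifold $X'$ and a proper analytic mapping $\varphi:X'\to V$ with image in $X$, such that $\varphi^{-1}(\operatorname{Sing}X)$ is a simple normal crossings hypersurface, and its complement is a disjoint union of $2^k$ open sets, each mapped isomorphically onto $\operatorname{Reg}X$.*

(2) *There are an $n$-dimensional manifold $V'$ and a proper analytic mapping $\varphi:V'\to V$, such that $B'=\varphi^{-1}(\operatorname{Sing}X)$ is a simple normal crossings hypersurface, $V'\setminus B'$ is a disjoint union of $2^n$ open sets, each mapped isomorphically onto $V\setminus\operatorname{Sing}X$, and the closure of $\varphi^{-1}(\operatorname{Reg}X)$ is a submanifold transverse to $B'$.*

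We turn to (1.2). A subset of $\mathbb R^m$ is *definable* (or *globally subanalytic*) if it is subanalytic in $\mathbb P^m$. A function is definable if its graph is. For a definable submanifold $M$, let $\mathcal S(M)$ denote the ring of definable analytic functions on $M$. Then $\mathcal S$ is a sheaf on the *definable site* of $M$, which consists of the open definable subsets with finite coverings. An $\mathcal S$-module is *coherent* if it has a finite presentation on each member of such a covering of $M$.

**Theorem 1.6.** *Let $M$ be a definable submanifold of $\mathbb R^m$. Then:*

(1) *$\mathcal S(M)$ is a regular Noetherian ring of dimension $\dim M$.*

(2) *Every coherent $\mathcal S$-module $\mathcal F$ is generated by finitely many global sections, and $H^q(M,\mathcal F)=0$ for $q\ge1$. The functor of global sections is an equivalence between coherent $\mathcal S$-modules and finitely generated $\mathcal S(M)$-modules.*

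(3) *If $X$ is a closed definable submanifold of $M$, then the restriction $\mathcal S(M)\to\mathcal S(X)$ is surjective, and its kernel generates the ideal of $X$ in the ring $\mathcal O_x$ of analytic germs at every $x\in M$.*

Fujita and Shiota [FS] proved that $\mathcal S(M)$ is Noetherian when $\dim M\le3$. For Nash functions, the analogues of (1) and (3) are classical (see [CRS]), but the analogue of (2) is false, already for $M=\mathbb R$ [Hu].

The difficulty in globalizing a local blowing-up is that its centre need not extend to a closed analytic set of the same dimension [BP, §3]. Square roots provide a way around this.

**Example 1.7.** Let $b(x)=1-|x|^2$. The substitution $\varepsilon=\eta(\eta+b(x))$ maps the manifold with corners $\{(x,\eta):\eta\ge0,\ \eta+b(x)\ge0\}$ homeomorphically onto the half-space $\{\varepsilon\ge0\}$, and is an isomorphism of the interiors. The face $\{\eta=0\}$ is the closed unit ball. An analytic subset of $\{\varepsilon=0\}$ defined only near this ball therefore determines a closed analytic subset of the new manifold.

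Accordingly, we work with the following functions. A *program* on an open definable set $U\subset\mathbb R^m$ is a finite sequence of functions $g_1,\dots,g_s$ on $U$ that begins with the coordinates, and in which each later $g_j$ is obtained from its predecessors in one of three ways:

(E1) $g_j$ is a real polynomial in them.

(E2) $g_j=g_i^{\,q}$, where $q\in\mathbb Q$ and $g_i>0$ on $U$.

(E3) $g_j=F(g_{i_1},\dots,g_{i_l})$, where $(g_{i_1},\dots,g_{i_l})$ maps $U$ into a compact box and $F$ is analytic near that box.

A function is *elementary on $U$* if it occurs in a program on $U$. Such a function belongs to $\mathcal S(U)$. The results above all follow from a converse:

**Theorem 1.8.** *Let $K\subset U\subset\mathbb R^m$ be definable, with $K$ closed in $\mathbb R^m$ and $U$ open. Let $f\in\mathcal S(U)$ be bounded. Then there is a bounded mapping $u:\mathbb R^m\to\mathbb R^l$, elementary on all of $\mathbb R^m$, with the following property. Every point of $\overline{u(K)}$ has an open neighbourhood $W$ such that $u^{-1}(W)\subset U$ and $f=F\circ u$ on $u^{-1}(W)$, for some analytic function $F$ on $W$.*

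In Section 2, we deduce Theorem 1.3 and Corollary 1.5 from Theorem 1.8. In Section 3, we prove Theorem 1.6; our use of compactifications there is modelled on Raynaud's use of formal models in rigid geometry [R]. Theorem 1.8 is proved in Sections 4 and 5, which are independent of Sections 2 and 3.

We use cell decomposition and the dimension theory of definable sets freely [DM2]. We also use distance functions, without comment, to shrink definable neighbourhoods and finite coverings. Throughout,
$$\rho(x)=\frac1{2+|x|^2}\le\frac12 .$$
By *Łojasiewicz's inequality*, a continuous definable function on a closed subset of $\mathbb R^m$ is bounded in absolute value by a power of $1/\rho$.

## 2. Desingularization of subanalytic sets

We use canonical resolution of singularities [BM2, §13], [W] in three forms:

- desingularization of a reduced analytic space, which is an isomorphism over the smooth points;
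- monomialization of an analytic function on a manifold, which is an isomorphism where the function is nonzero;
- embedded desingularization of a reduced subspace $Y$ of a manifold, relative to an ordered normal crossings divisor $D$, which is an isomorphism outside $\operatorname{Sing}Y\cup D$.

Each is given by a proper morphism and commutes with isomorphisms between open subsets.

A *colouring* of a $d$-dimensional manifold with corners assigns distinct labels in $\{1,\dots,d\}$ to the local boundary hypersurfaces at each point, in a locally constant way.

**Lemma 2.1.** *Let $Z$ be a real analytic space, $Z_1$ a closed subspace, and $\varepsilon$ an analytic function on $Z$. Let $M$ be open and closed in $\{\varepsilon>0\}$. Assume that $Z$ is smooth of dimension $d$ along $M$, and that $Z_1$ is smooth along $M_1=M\cap Z_1$. Then there are a coloured manifold with corners $N$ and a proper analytic mapping $N\to Z$ identifying the interior of $N$ with $M$, such that the closure of $M_1$ is a transverse submanifold. The construction commutes with isomorphisms between open subsets.*

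*Proof.* Desingularize $Z_{\rm red}$ and discard the components on which $\varepsilon\equiv0$. Monomialize $\varepsilon$. Then desingularize the reduced inverse image of $Z_1$ relative to the resulting divisor, and discard the components of its strict transform on which $\varepsilon\equiv0$. None of these operations changes $M$. We get a manifold $Z'$, which we can assume has dimension $d$, a normal crossings hypersurface $D=\{\varepsilon=0\}$, and a submanifold $Z_1'$ transverse to $D$ with $Z_1'\cap M=M_1$.

For $j=d,d-1,\dots,2$ in turn, blow up the locus where $j$ branches of the strict transform of $D$ meet. Transversality is preserved, and $\{\varepsilon=0\}$ becomes a union of $d$ smooth closed hypersurfaces (possibly empty) with normal crossings. These are the strict transforms of $D$ and of the $d-1$ exceptional divisors.

Now $M$ is a union of components of $\{\varepsilon\ne0\}$, so it is locally a union of open orthants. Let $N$ be the set of pairs consisting of a point of $\overline M$ and the germ of one of these orthants at that point. The closed orthants are charts of $N$, and the $d$ hypersurfaces give the colouring. $\square$

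We will apply the lemma when $Z$ is given only locally along a Hausdorff space $\overline M$, and the local descriptions of $(Z,Z_1,\varepsilon)$ agree as germs at each point of $\overline M$. The local manifolds $N$ then patch together, since the isomorphisms between them are the identity on the dense subset $M$. The result is proper over $\overline M$.

A function on a subset of $\mathbb R^n$ is *locally definable* if its restriction to every ball is definable. By Tamm's theorem [T], [BM1, §7], the analytic locus of a continuous subanalytic function is subanalytic, as is the smooth part of a subanalytic set, and a $C^\infty$ subanalytic function is analytic. The approximation theorem of A. and G. Valette [VV] therefore gives:

(2.2) Every continuous definable function on a definable submanifold $M$ is a uniform limit of elements of $\mathcal S(M)$.

**Lemma 2.3.** *Let $X\subset\mathbb R^n$ be closed and subanalytic. Then there is a locally definable analytic function $\tau:\mathbb R^n\setminus X\to(0,1]$ that tends to $0$ at every boundary point of $X$.*

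*Proof.* Write $X$ as a locally finite union of nonempty compact subanalytic sets $X_k$. Approximating $1/\operatorname{dist}(\cdot,X_k)$ by (2.2) and squaring, we get $f_k\in\mathcal S(\mathbb R^n\setminus X_k)$ that is nonnegative and tends to $+\infty$ at $X_k$.

Let $O_j=\{|x|<j\}$, and let $\phi_j$ be the sum of the $f_k$ for which $X_k$ meets $O_j$. For $i<j$, the difference $\phi_j-\phi_i$ is a sum of functions $f_k$ that are analytic on $O_i$. These sums form a cocycle. Since $H^1(\mathbb R^n,\mathcal O)=0$ [C], there are analytic functions $\psi_j$ on $O_j$ such that the $\phi_j+\psi_j$ patch to a function $f$ on $\mathbb R^n\setminus X$. Take $\tau=1/(1+f^2)$. $\square$

Let $H=\mathbb R^n\times(0,\infty)$, with coordinates $(x,\varepsilon)$. The mapping $(x,\varepsilon)\mapsto(x,\varepsilon-1/\varepsilon)$ is an elementary isomorphism $H\to\mathbb R^{n+1}$. Theorem 1.8 therefore holds with $H$ in place of $\mathbb R^m$.

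**Proposition 2.4.** *Consider finitely many triples $(K,T,h)$, where $K\subset T\subset H$ are subanalytic in $\mathbb R^{n+1}$, $K$ is closed in $H$, $T$ is open, and $h:T\to\mathbb R$ is analytic and locally definable. Then $H$ is the interior of a manifold with corners $N_0$ such that:*

(1) *The inclusion of $H$ extends to a proper analytic mapping $N_0\to\mathbb R^{n+1}$.*

(2) *For each triple, the closure of $K$ in $N_0$ has an open neighbourhood $W$ such that $W\cap H\subset T$ and $h$ extends to a section of $\mathcal O_{N_0}[1/\varepsilon]$ on $W$.*

*Proof.* We treat one triple; for several, we use all of the programs constructed below together. Choose a locally finite family of open balls $B_k=\{b_k>0\}$ in $\mathbb R^n$, where $b_k=r_k^2-|x-a_k|^2$, and closed balls $B_k'\subset B_k$ that cover $\mathbb R^n$. As in Example 1.7, put
$$\eta_k=\tfrac12\Big(\sqrt{b_k^2+4\varepsilon}-b_k\Big),\qquad \theta_k(x,\varepsilon)=(x,\eta_k).$$
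Then $\varepsilon=\eta_k(\eta_k+b_k)$. So $\theta_k:H\to H$ is elementary and injective, and restricts to an automorphism of $B_k\times(0,\infty)$.

Let $K_k=K\cap(B'_k\times(0,1])$. Choose a definable open neighbourhood $U_k$ of $K_k$ whose closure in $H$ lies in $T\cap(B_k\times(0,2))$. By Łojasiewicz's inequality, $\varepsilon^{L_k}h$ is bounded on $U_k$ for some $L_k$. The set $\theta_k(K_k)$ is closed in $H$. Apply Theorem 1.8 to $\theta_k(K_k)\subset\theta_k(U_k)$ and $(\varepsilon^{L_k}h)\circ\theta_k^{-1}$, to get a bounded elementary mapping $u_k$ on $H$. Put $v_k=u_k\circ\theta_k$. Since $\theta_k$ is injective, we have:

(2.5) Every point of $\overline{v_k(K_k)}$ has a neighbourhood $W'$ such that $v_k^{-1}(W')\subset U_k$ and $\varepsilon^{L_k}h=F\circ v_k$ on $v_k^{-1}(W')$, with $F$ analytic on $W'$.

Choose a program for $v_k$ that first computes $\eta_k$ and then runs a program for $u_k$ at $(x,\eta_k)$. Suppose that $x\notin\overline B_k$. Near $(x,0)$ in $\mathbb R^{n+1}$, we have $b_k^2+4\varepsilon>0$, and $\eta_k$ is analytic and positive. Therefore:

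(2.6) If $x\notin\overline B_k$, the $k$th program extends analytically to a neighbourhood of $(x,0)$, and the conditions in (E2) and (E3) still hold there.

Let $\Lambda$ be a finite set of indices, and let $g=(g_1,\dots,g_s)$ be the concatenation of the corresponding programs. Regard $g$ as a mapping $H\to\mathbb R^{n+1}\times(\mathbb P^1)^{s-n-1}$. The closure $Y_\Lambda$ of $g(H)$ is proper over $\mathbb R^{n+1}$.

Each step of the program gives one equation in the coordinates $y_1,\dots,y_s$ of the target. For (E1), it is polynomial. For (E2), with $q=a/b$ and $b>0$, it is $y_j^b=y_i^a$, with denominators cleared. We homogenize these equations in each factor $\mathbb P^1$. For (E3), the equation is $y_j=F(y_{i_1},\dots,y_{i_l})$, which makes sense near $Y_\Lambda$.

Together, the equations define a closed subspace $Z_\Lambda$ of a neighbourhood of $Y_\Lambda$. Along $g(H)$, their Jacobian matrix with respect to $y_{n+2},\dots,y_s$ is triangular and invertible. Thus $Z_\Lambda\to\mathbb R^{n+1}$ is a local isomorphism there, and $g(H)$ is smooth and open in $Z_\Lambda$. As a graph, it is also closed in $\{\varepsilon>0\}$.

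Over a bounded open set $O\subset\mathbb R^n$, take $\Lambda$ to contain every $k$ such that $\overline B_k$ meets $O$. By (2.6) and the same Jacobian computation, adding further indices changes neither $Y_\Lambda$ nor the germs of $Z_\Lambda$ along it, over $O$. Lemma 2.1, with $Z_1=\emptyset$, therefore gives $N_0$ satisfying (1). Each $v_k$ is bounded and has components among the $y_j$, so it extends analytically to $N_0$.

A point of the closure of $K$ at which $\varepsilon=0$ lies in the closure of some $K_k$. Near such a point, (2.5) gives the required extension of $h$. The other points of the closure lie in $K$. The local extensions agree because $H$ is dense. $\square$

*Proof of Theorem 1.3.* By Grauert's theorem [Gr], we can assume that $V$ is a closed submanifold of $\mathbb R^n$. Apply Lemma 2.3 to $X=\overline M\setminus M$, and replace $M$ and $M_1$ by the graphs of $\tau$ over them. These are closed submanifolds of $H$, subanalytic in $\mathbb R^{n+1}$ and contained in $\{\varepsilon\le1\}$.

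Let $T\subset H$ be the set where $\frac12\operatorname{dist}(\cdot,M)^2$ is analytic, and let $h$ be its gradient on $T$. Then $T$ is a subanalytic open neighbourhood of $M$, and $|h|=\operatorname{dist}(\cdot,M)$. Along $M$, $dh$ is the projection onto the normal space. So the components of $h$ generate the ideal sheaf of $M$ on $T$. Put
$$K=\{y\in H:\operatorname{dist}(y,M)\le\operatorname{dist}(y,\mathbb R^{n+1}\setminus T)\},$$
and let $K'$ be the boundary of $K$ in $H$. Then $K\subset T$ is a neighbourhood of $M$, and $K'\subset T\setminus M$. Apply Proposition 2.4 to the triples $(K,T,h_i)$, to $(K',T\setminus M,1/|h|^2)$, and to the corresponding triples for $M_1$.

Write $\mathcal O=\mathcal O_{N_0}$. Near the closure $\overline K$ of $K$ in $N_0$, let
$$\mathcal J=\mathcal O\cap\sum_i h_i\,\mathcal O[1/\varepsilon].$$
This ideal is coherent, since it is locally the saturation of a coherent ideal with respect to $\varepsilon$. It equals $\mathcal O$ near $\overline{K'}$, where $|h|^2$ is invertible in $\mathcal O[1/\varepsilon]$. Every point of $N_0$ has arbitrarily small neighbourhoods whose intersections with $H$ are connected, so the topological boundary of $\overline K$ in $N_0$ lies in $\overline{K'}$. Setting $\mathcal J=\mathcal O$ outside $\overline K$, we thus get a coherent ideal on $N_0$ whose restriction to $H$ is the ideal of $M$. We get an ideal $\mathcal J_1$ for $M_1$ in the same way.

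In a chart of $N_0$, extended across the boundary, let $Z$ and $Z_1$ be defined by $\mathcal J$ and $\mathcal J+\mathcal J_1$. Their germs along $\overline M$ are independent of the extension. The set $M$ is smooth and open in $Z$, and closed in $Z\cap\{\varepsilon>0\}$. Lemma 2.1 gives a coloured manifold with corners $N$ with interior $M$, in which the closure of $M_1$ is transverse. The composite $N\to N_0\to\mathbb R^{n+1}\to\mathbb R^n$ has image in $V$, and it is proper because $0\le\varepsilon\le1$ on $N$. $\square$

*Proof of Corollary 1.5.* We double along the boundary (cf. [BP, §2.2]). Let $N$ be a coloured manifold with corners of dimension $d$. In $N\times\{\pm1\}^d$, identify $(p,s)$ with $(p,s')$ whenever $s_i=s_i'$ for all colours $i$ that do not occur at $p$. Call the quotient $N'$.

In a chart of $N$, replace the boundary coordinate $x_i$ of colour $i$ by $t_i=s_i\sqrt{x_i}$. A change of chart multiplies $x_i$ by a positive unit, so we get an analytic atlas on $N'$. The mapping $N'\to N$ is proper and analytic. The inverse image of $\partial N$ has simple normal crossings, and its complement consists of $2^d$ copies of the interior of $N$. A transverse submanifold lifts to a submanifold transverse to this hypersurface.

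The manifold constructed in the proof of Theorem 1.3 is coloured, and $\pi(\partial N)\cap M=\emptyset$. For (1), take $M=\operatorname{Reg}X$. For (2), take $M=V\setminus\operatorname{Sing}X$ and $M_1=\operatorname{Reg}X$. $\square$

## 3. Coherent sheaves and extension of subanalytic functions

Let $M$ be a definable submanifold. Replacing $M$ by the graph of an analytic approximation (2.2) to $1/\operatorname{dist}(\cdot,\overline M\setminus M)$ if necessary, we assume that $M$ is closed in $\mathbb R^m$.

A *model* of $M$ is a compact manifold with corners $N$, with interior $M$, to which $\rho$ and the $\rho x_i$ extend analytically. Put $\mathcal A_N=\mathcal O_N[1/\rho]$. A section of $\mathcal A_N$ on an open set $W$ is definable on $W'\cap M$, for every semianalytic $W'$ that is relatively compact in $W$. This follows by taking the image of $W'\cap M$ under $(\rho,\rho x,F)$, where $F$ is a numerator of the section. In particular, $\mathcal A_N(N)\subset\mathcal S(M)$.

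By patching extensions of its charts, we can regard $N$ as a compact subset of a manifold without boundary. So Cartan's Theorems A and B hold for coherent $\mathcal O_N$-modules [C], [Gr].

**Proposition 3.1.** *Consider finitely many triples $(K,U,f)$, where $K\subset U\subset M$ are definable, $K$ is closed, $U$ is open in $M$, and $f\in\mathcal S(U)$. Then there is a model $N$ in which each $f$ extends to a section of $\mathcal A_N$ near the closure of $K$. The extension is analytic whenever $f$ is bounded on a definable neighbourhood of $K$.*

*Proof.* After shrinking $U$ and multiplying by a power of $\rho$ if necessary, we can assume that $f$ is bounded. Compose $f$ with the retraction of a definable tubular neighbourhood of $M$, and apply Theorem 1.8. Let $u$ consist of all the resulting elementary functions. The image of $M$ under $(\rho,\rho x,u)$ is a bounded subanalytic submanifold. Theorem 1.3 gives a model on which $u$ is analytic. Near each point of the closure of $K$, we have $f=F\circ u$ with $F$ analytic. $\square$

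**Lemma 3.2.** *The homomorphism $\mathcal S(M)\to\mathcal O_x$ is flat, for every $x\in M$. If $J\subset\mathcal S(M)$ is a finitely generated ideal and $f\in\mathcal S(M)$ belongs to $J\mathcal O_x$ for all $x\in M$, then $f\in J$.*

*Proof.* Finitely many elements of $\mathcal S(M)$ become analytic on a model $N$ after multiplication by a power of the unit $\rho$. By Theorem A, the sheaf of relations among them is generated by finitely many relations with coefficients in $\mathcal O(N)\subset\mathcal S(M)$. This proves flatness.

Apply this to $f$ together with generators of $J$. The coefficients $a_1,\dots,a_r$ of $f$ in the generating relations have no common zero in $M$, and $a_if\in J$. Since $\sum a_i^2$ is a unit of $\mathcal S(M)$, we get $f\in J$. $\square$

**Lemma 3.3.** *Let $J\subset\mathcal S(M)$ be a finitely generated ideal. Then $M$ has a finite partition into definable sets $C$ such that, for every $f\in\mathcal S(M)$, the set $\{x\in C:f\in J\mathcal O_x\}$ is either empty or all of $C$.*

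*Proof.* We can assume that $J$ has generators that are analytic on a model $N$. The Hilbert–Samuel function $k\mapsto\dim\mathcal O_x/(J\mathcal O_x+\mathfrak m_x^{k+1})$ is Zariski-semicontinuous in $x$ [BM2, §9]. So only finitely many such functions occur on $N$, each on a semianalytic set. Let the sets $C$ be the connected components of the intersections of these sets with $M$.

Over $C$, the spaces $(J\mathcal O_x+\mathfrak m_x^{k+1})/\mathfrak m_x^{k+1}$ have constant dimension and are locally spanned by continuous sections of the bundle of $k$-jets. Therefore $f\in J\mathcal O_x+\mathfrak m_x^{k+1}$ is a closed condition on $x\in C$. By Krull's theorem, so is $f\in J\mathcal O_x$. The latter condition is also open. $\square$

*Proof of Theorem 1.6(1).* We follow the pattern of Frisch's argument [F]. Let $I$ be an ideal. For a finitely generated ideal $J\subset I$, put $\Delta(J)=\{x:J\mathcal O_x\ne I\mathcal O_x\}$. This is a union of sets $C$ from Lemma 3.3, so it is definable. For each such $C$, choose an element of $I$ that lies in $J\mathcal O_x$ for no $x\in C$. Adjoining these elements to $J$ gives an ideal $J'$ such that $\Delta(J)$ is the support of $J'\mathcal O_M/J\mathcal O_M$. So $\Delta(J)$ is also a closed analytic set.

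Partition $\Delta(J)$ into finitely many connected definable submanifolds, and choose a point in each. Enlarge $J$ to a finitely generated $J''\subset I$ such that $J''\mathcal O_x=I\mathcal O_x$ at these points. Then $\Delta(J'')\subset\Delta(J)$ meets each of the submanifolds in a proper analytic subset, so it has smaller dimension. After finitely many steps, $\Delta(J)=\emptyset$. Then $I=J$, by Lemma 3.2.

A proper ideal has a zero, since otherwise the sum of the squares of its generators would be a unit. So the maximal ideals correspond to the points $x\in M$. The localization of $\mathcal S(M)$ at $x$ maps faithfully flatly to $\mathcal O_x$, and its maximal ideal generates $\mathfrak m_x$. It is therefore regular, of dimension $\dim M$. $\square$

Sheaves on the definable site are the same as sheaves on the space $\widetilde M$ of ultrafilters of definable subsets of $M$, whose topology is generated by the open definable sets [EJP].

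Given a finite definable open covering $\{U_i\}$ of $M$, we can use (2.2) to choose closed definable sets $K_i\subset U_i$ and bounded functions $\beta_i\in\mathcal S(M)$ such that
$$\max_i\beta_i\ge1\ \text{ on }M,\qquad \beta_i\le-1\ \text{ outside }K_i.\tag{3.4}$$
If the $\beta_i$ are analytic on a model $N$, then the open sets $W_i=\{\beta_i>-1\}$ cover $N$, and $W_{i_0}\cap\dots\cap W_{i_q}$ lies in the closure of $K_{i_0}\cap\dots\cap K_{i_q}$.

For an $\mathcal S(M)$-module $E$, let $\widetilde E$ be the sheaf associated to $U\mapsto E\otimes_{\mathcal S(M)}\mathcal S(U)$.

**Lemma 3.5.** *The functor $E\mapsto\widetilde E$ is exact. If $E$ is finitely generated, then $H^0(M,\widetilde E)=E$, and $H^q(M,\widetilde E)=0$ for $q\ge1$.*

*Proof.* The maximal ideals of $\mathcal S(U)$ correspond to points $x\in U$, and $\mathcal O_x$ is faithfully flat over the localizations of both $\mathcal S(M)$ and $\mathcal S(U)$ at $x$. So $\mathcal S(U)$ is flat over $\mathcal S(M)$, and the functor is exact.

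Consider a Čech $q$-cocycle of $\mathcal S$ for a finite covering $\{U_i\}$, where $q\ge1$. By Proposition 3.1, it induces a cocycle of $\mathcal A_N$ for the covering $\{W_i\}$ of some model. Since $N$ is compact and $\mathcal A_N$ is a direct limit of copies of $\mathcal O_N$, Theorem B gives $H^q(N,\mathcal A_N)=0$. So the cocycle is a coboundary on a finite refinement. Shrink the refinement to a covering by relatively compact semianalytic open subsets, and restrict to $M$. This shows that $\check H^q(M,\mathcal S)=0$.

The same holds for every open definable subset of $M$. Hence $H^q(M,\mathcal S)=0$, by Cartan's criterion [Go, II.5.9.2]. The lemma follows for projective $E$. By Theorem 1.6(1), every finitely generated module has finite projective dimension, and the general case follows by induction on this dimension. $\square$

*Proof of Theorem 1.6(2).* By Lemma 3.5, it is enough to show that a coherent sheaf $\mathcal F$ has a finite presentation on all of $M$.

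Write $\mathcal F|_{U_i}=\operatorname{coker}P_i$, where $\{U_i\}$ is a finite covering and $P_i$ is a matrix over $\mathcal S(U_i)$. Apply Lemma 3.5 to the double and triple intersections. We see that the identifications $\operatorname{coker}P_j\to\operatorname{coker}P_i$ are given by matrices $G_{ij}$ over $\mathcal S(U_i\cap U_j)$, with $G_{ii}=1$, and that
$$G_{ij}P_j=P_iQ_{ij},\qquad G_{ij}G_{jk}-G_{ik}=P_iR_{ijk}$$
for suitable matrices $Q_{ij}$, $R_{ijk}$ on these intersections.

Take $K_i$ and $\beta_i$ as in (3.4). Choose $L$ so that each $\rho^LG_{ij}$ is bounded on a definable neighbourhood of $K_i\cap K_j$, and put
$$\chi_i=\beta_i+\sqrt{\beta_i^2+\rho^L}.$$
By Proposition 3.1, there is a model $N$ on which the $\beta_i$ and $\chi_i$ are analytic, all the matrices above have entries in $\mathcal A_N$ on the corresponding intersections of the $W_i$, and $\rho^LG_{ij}$ is analytic on $W_i\cap W_j$. The cokernels of the $P_i$ over $\mathcal A_N$ patch to an $\mathcal A_N$-module $\mathcal G$. We will find a coherent $\mathcal O_N$-submodule $\mathcal L$ such that $\mathcal L[1/\rho]=\mathcal G$.

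Let $\mathcal L_i\subset\mathcal G|_{W_i}$ be the $\mathcal O_N$-submodule spanned by the standard generators. It is coherent, since it is locally the quotient of a coherent sheaf by its $\rho$-power torsion. On $W_i\cap W_j$, we have $\rho^L\mathcal L_i\subset\mathcal L_j$. For $p\in N$, set
$$\mathcal L_p=\sum_{i:\ p\in W_i}\chi_i\mathcal L_{i,p}.$$
The function $\chi_i$ is a unit where $\beta_i>0$. It is divisible by $\rho^L$ where $\beta_i<0$, because $\chi_i(\chi_i-2\beta_i)=\rho^L$. Choose $j$ with $\beta_j(p)\ge1$. If $p\in W_i$ and $\beta_i(p)<0$, then
$$\chi_i\mathcal L_{i,p}\subset\rho^L\mathcal L_{i,p}\subset\mathcal L_{j,p}=\chi_j\mathcal L_{j,p}.$$
So, at any point, the terms with $\beta_i<0$ can be omitted from the sum. It follows that $\mathcal L=\sum_{\beta_i(p)\ge0}\chi_i\mathcal L_i$ throughout a neighbourhood of $p$. There, $\mathcal L$ is of finite type and $\mathcal L_j\subset\mathcal L\subset\rho^{-L}\mathcal L_j$. Hence $\mathcal L$ is coherent and $\mathcal L[1/\rho]=\mathcal G$.

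By Theorem A, $\mathcal L$ has a global finite presentation, so $\mathcal G$ has one over $\mathcal A_N$. Let $\lambda:\widetilde M\to N$ send each ultrafilter to its limit. Then $\lambda$ is continuous, and restriction of functions makes it a morphism of ringed spaces $(\widetilde M,\mathcal S)\to(N,\mathcal A_N)$. The sheaf $\lambda^*\mathcal G$ is patched from the $\operatorname{coker}P_i$ by the $G_{ij}$, on the open sets $\lambda^{-1}(W_i)\subset\widetilde U_i$. Thus $\lambda^*\mathcal G=\mathcal F$. Since $\lambda^*$ is right exact, $\mathcal F$ has a global finite presentation. $\square$

*Proof of Theorem 1.6(3).* Let $r:T\to X$ be the retraction of a definable tubular neighbourhood of $X$ in $M$, and put $h(y)=y-r(y)$. The components of $h$ generate the ideal of $X$ in $\mathcal O_y$, for all $y\in T$.

The sheaf $\mathcal H:U\mapsto\mathcal S(U\cap X)$ vanishes on $M\setminus X$. Composition with $r$ shows that $\mathcal S\to\mathcal H$ is an epimorphism. Over $T$, its kernel is generated by the components of $h$, by Lemma 3.2 applied to the open definable subsets of $T$. So $\mathcal H$ is coherent. By (2) and Lemma 3.5, $\mathcal S(M)\to\mathcal S(X)$ is surjective, and its kernel generates the kernel of $\mathcal S\to\mathcal H$. $\square$

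## 4. Control of Taylor expansions

In this section, we show that a definable analytic function is elementary on each member of a finite open covering. For this purpose, control of the radii of convergence, as in [B], has to be strengthened to control of the whole Taylor expansion. Expansions of this kind in one variable were used by van den Dries and Miller [DM1]. Recovering convergence after a monomial substitution is a classical device in connection with Gabrielov's theorem (cf. [EH]).

A *term* is a function on $\mathbb R^m$ built from coordinates and constants by addition, multiplication and the following operations:

- $t\mapsto1/t$, where $1/0=0$;
- $t\mapsto t^{1/j}$, taken to be $0$ for $t\le0$;
- $(t_1,\dots,t_l)\mapsto\widetilde F(t_1,\dots,t_l)$, where $F$ is analytic near $[-1,1]^l$, and $\widetilde F$ equals $F$ on this cube and $0$ elsewhere.

Every definable set is described by sign conditions on terms, and every definable function is piecewise a term [DD], [DMM, §2]. The characteristic function of $\{t>0\}$ is the term $t^{1/2}\cdot(1/t^{1/2})$. Therefore:

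(4.1) Every definable function $\mathbb R^m\to\mathbb R$ is a term.

Let $X$ be a definable set, and let $w=(w_1,\dots,w_k)$. We say that a family of convergent series $g_x\in\mathbb R\{w\}$, $x\in X$, is *controlled* if, on each piece of a finite definable partition of $X$,
$$g_x(w)=c(x)\,F\big(v(x),\,w/r(x)\big).\tag{4.2}$$
Here $c$, $r$ and $v$ are definable, $r>0$, $v$ takes values in a compact box $Q$, and $F$ is analytic near $Q\times\{0\}$. We can replace $r$ by any smaller positive definable function $r'$, by adjoining $r'/r$ to $v$.

A *monomial substitution* is a mapping $w\mapsto w^A=(w^{A_1},\dots,w^{A_k})$, where $A$ is a nonsingular matrix with rows $A_j\in\mathbb N^k$. It takes the monomial $w^\beta$ to $w^{\beta A}$.

**Lemma 4.3.** (1) *The controlled families form a ring that contains the $w_i$ and all definable functions of $x$.*

(2) *If $g^1,\dots,g^l$ are controlled, $(g^1_x(0),\dots,g_x^l(0))$ lies in a compact box for all $x$, and $G$ is analytic near this box, then $G(g^1,\dots,g^l)$ is controlled.*

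(3) *Let $\alpha\in\mathbb N^k$. A family $g_x(w)$ of convergent series is controlled if and only if $w^\alpha g_x(w^A)$ is controlled.*

(4) *If $g$ is controlled, then there are a monomial substitution and a finite definable partition of $X$ such that, on each piece, either $g_x=0$ or $g_x(w^A)=c(x)w^\alpha e_x(w)$, where $c$ is definable with constant nonzero sign, $\alpha$ is constant, $e$ is controlled, and $e_x(0)=1$.*

*Proof.* (1) Given two expressions (4.2), we can assume that they have the same $r$. Their product then has the same form. For their sum, take $c=1+|c_1|+|c_2|$ and adjoin $c_1/c$ and $c_2/c$ to $v$.

(2) Write $F(v,W)-F(v,0)=\sum W_iF_i(v,W)$. If $r'\le r/(1+|c|)$ and $W=w/r'$, then
$$g_x(w)-g_x(0)=\sum_i\frac{cr'}r\,W_i\,F_i\Big(v,\frac{r'}rW\Big),$$
and $cr'/r$, $r'/r$ are bounded. So $g^j_x=g^j_x(0)+H_j(v'(x),w/r'(x))$, with common $v'$ and $r'$, where $H_j(\cdot,0)=0$. The function $G(a+H(v',W))$ of $(a,v',W)$ gives the required expression.

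(3) Suppose that $g$ satisfies (4.2), with $r\le1$. Then $w^{A_j}/r=r^{|A_j|-1}(w/r)^{A_j}$, and the first factor is bounded. This proves "only if".

Conversely, suppose that $w^\alpha g_x(w^A)=cF(v,w/r)$. Write $F=\sum F_\gamma(v)W^\gamma$. By Cauchy's inequalities, $|F_\gamma|\le C^{1+|\gamma|}$ on a fixed complex neighbourhood of $Q$. So $F^\flat(v,W)=\sum_\beta F_{\alpha+\beta A}(v)W^\beta$ is analytic near $Q\times\{0\}$. Since $\beta\mapsto\beta A$ is injective, comparison of coefficients gives
$$g_x(w)=c\,r^{-|\alpha|}F^\flat\big(v,\ w_1/r^{|A_1|},\dots,w_k/r^{|A_k|}\big).$$
This has the form (4.2), with radius $\min_jr^{|A_j|}$.

(4) Order $\mathbb N^k$ componentwise. Let $\Gamma$ be the set of exponents that are minimal in the support of $F(v,\cdot)$, for some $v\in Q$. We claim that $\Gamma$ is finite. Otherwise, by Dickson's lemma, it contains a strictly increasing sequence $\gamma_1<\gamma_2<\cdots$. For each $j$, there is then a point of $Q$ at which $F_{\gamma_j}\neq0$ and $F_{\gamma_i}=0$ for all $i<j$. This is impossible, because the ring of analytic germs along $Q$ is Noetherian [F].

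Take the union of these sets $\Gamma$ over the pieces of the partition. For the columns of $A$, choose linearly independent positive integer vectors in a single component of the complement of the hyperplanes $(\gamma-\gamma')^\perp$, where $\gamma\ne\gamma'$ are in $\Gamma$. Then $\Gamma A$ is totally ordered. If $g_x\ne0$, the support of $g_x(w^A)$ therefore has a least element $\alpha\in\Gamma A$. This element and its coefficient depend definably on $x$. Partition $X$ accordingly, and use (1) and (3). $\square$

**Proposition 4.4.** *Let $f(x,z)$ be a definable function such that $f(x,\cdot)$ is defined and analytic near $0\in\mathbb R^k$, for every $x\in X$. Then its Taylor expansions $\widehat f_x$ at $z=0$ form a controlled family.*

*Proof.* Say that a function $t(x,w)$ is *good* if there are $\alpha\in\mathbb N^k$ and a controlled family $g$ such that, for each $x\in X$, we have $t(x,w)=w^{-\alpha}g_x(w)$ for all $w$ in the open positive orthant that are close enough to $0$. Good functions form a ring that is stable under monomial substitutions. Goodness can be checked on the pieces of a finite definable partition of $X$.

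We claim that every term becomes good after a monomial substitution. We treat the subterms in order of construction, composing the substitutions. It is enough to show that each of the three operations above, applied to good functions, gives a function that is good after a further substitution.

If $t$ is good, then by Lemma 4.3(4) we can assume that $t=0$ or $t=c(x)w^\alpha e_x(w)$, where $\alpha\in\mathbb Z^k$. This form is preserved by further substitutions. For small $w$, the sign of $t$ is that of $c$. By Lemma 4.3(2), $1/t$ is good, and $t^{1/j}$ is good after the substitution $w_i\mapsto w_i^j$.

Consider $\widetilde F(t_1,\dots,t_l)$, where the $t_i$ are good. Put all $t_i$ and $1-t_i^2$ in the preceding form. On a given piece, there are two cases. If some $|t_i|>1$ for all small $w$, then the result is $0$. Otherwise, every $|t_i|\le1$ for all small $w$. Then the exponents of the $t_i$ are nonnegative, so the $t_i$ are given by controlled families with constant terms in $[-1,1]$. Lemma 4.3(2) applies, and the claim is proved.

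Extend $f$ by zero and use (4.1). For suitable $A$ and $\alpha$, the series $w^\alpha\widehat f_x(w^A)$ agree with a controlled family on the positive orthant near $0$, hence as power series. By Lemma 4.3(3), $\widehat f$ is controlled. $\square$

**Corollary 4.5.** *Let $U\subset\mathbb R^m$ be open and definable, and let $f\in\mathcal S(U)$. Then $U$ has a finite covering by open definable subsets on each of which $f$ is elementary.*

*Proof.* A term is elementary on any open cell on which $t$ and $1-t^2$ have constant sign, for every subterm $t$. So, by (4.1), finitely many definable functions on an open subset of $\mathbb R^e$ are simultaneously elementary on finitely many open cells that cover it up to a set of dimension $<e$.

We show by induction on $e$ that every definable $E\subset U$ of dimension $e$ is covered by finitely many open sets as required. Sets of dimension $<e$ can be discarded. After partitioning and permuting coordinates, we can thus assume that $E$ is the graph of a definable mapping $\phi:X\to\mathbb R^{m-e}$, where $X\subset\mathbb R^e$ is open.

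Apply Proposition 4.4 to $f(x,\phi(x)+z)$. Partitioning and discarding again, we can assume that (4.2) holds throughout $X$, and that $\phi$, $c$, $v$ and $r$ are elementary on $X$. After multiplying $r$ by a small constant and rescaling $F$, we can assume that $F$ is analytic near $Q\times[-1,1]^{m-e}$. Using the maximum norm, let
$$U'=\Big\{(x,y):x\in X,\ \|y-\phi(x)\|<\min\big(r(x),\ \operatorname{dist}((x,\phi(x)),\mathbb R^m\setminus U)\big)\Big\}.$$
This is an open definable neighbourhood of $E$ in $U$. Its fibres over $X$ are cubes. By analytic continuation in each fibre,
$$f(x,y)=c(x)\,F\Big(v(x),\frac{y-\phi(x)}{r(x)}\Big)\quad\text{on }U'.$$
The right-hand side is elementary on $U'$. $\square$

## 5. Elementary functions at infinity

It remains to pass from functions that are elementary on open subsets to functions that are elementary on all of $\mathbb R^m$.

The bounded elementary functions on $\mathbb R^m$ embed $\mathbb R^m$ in a product of compact intervals. Let $\Omega$ be the closure of the image. Then $\Omega$ is compact, and every bounded elementary mapping $u$ on $\mathbb R^m$ extends continuously to $\Omega$. For $p\in\Omega$, we say that a property holds *near $p$* if it holds on $u^{-1}(W)\subset\mathbb R^m$, for some such $u$ and some neighbourhood $W$ of $u(p)$.

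To keep the arguments of an analytic function inside a cube, we use
$$\kappa(s,\delta)=\tfrac12\Big(\sqrt{(s+1)^2+\delta}-\sqrt{(s-1)^2+\delta}\Big),\qquad\delta\ge0 .$$
(A similar device appears in [VV].) We have $|\kappa|\le1$ and $|\kappa(s,\delta)-\kappa(s,0)|\le\sqrt\delta$, and $\kappa(s,0)$ is the point of $[-1,1]$ nearest to $s$. If $g$ is elementary on $\mathbb R^m$, then so is $\kappa(g,\rho^L)$.

The following lemma is an analogue of Mostowski's separation theorem [Mo].

**Lemma 5.1.** *Disjoint closed definable subsets $A_1$, $A_2$ of $\mathbb R^m$ have disjoint closures in $\Omega$.*

*Proof.* Suppose that $p$ lies in both closures. For $i=1,2$, the sets $A_i\cap\{|u-u(p)|\le\delta\}$, where $u$ is a bounded elementary mapping and $\delta>0$, form a filter base. Extend it to a maximal filter $\mathfrak F_i$ of closed definable sets. Every bounded elementary function $u$ tends to $u(p)$ along both filters.

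*For any definable set $D$, some member of $\mathfrak F_i$ lies in $D$ or in its complement.* To see this, choose $C\in\mathfrak F_i$ of least dimension. The boundary of $C\cap D$ relative to $C$ is closed and has smaller dimension, so it is not in $\mathfrak F_i$. By maximality, it is disjoint from some member $C'\subset C$. Then $C'\cap D$ is closed. By maximality again, it either belongs to $\mathfrak F_i$ or is disjoint from a member contained in $C'$.

Consequently, every term $t$ is continuous and has a constant sign $\operatorname{sgn}_it\in\{-1,0,1\}$ on some member of $\mathfrak F_i$. By Łojasiewicz's inequality, there is $L_0$ such that, on this member,
$$|t|\le\rho^{-L_0},\qquad\text{and}\qquad|t|\ge\rho^{L_0}\ \text{ if }\operatorname{sgn}_it\ne0.\tag{5.2}$$
We take the same $L_0$ for $i=1,2$.

Say that $t$ is *approximable* if, for every $L$, there is a single elementary function $g$ on $\mathbb R^m$ such that $|t-g|\le\rho^L$ both on a member of $\mathfrak F_1$ and on a member of $\mathfrak F_2$.

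*If $t$ is approximable, then $\operatorname{sgn}_1t=\operatorname{sgn}_2t$.* Indeed, take $L=L_0+2$. On a member of $\mathfrak F_i$, the function $s=g/\rho^{L_0}$ satisfies $s\le-\frac34$, $|s|\le\frac14$ or $s\ge\frac34$, according to $\operatorname{sgn}_it$. But the bounded elementary function $s/\sqrt{1+s^2}$ has the same limit along both filters.

*Every term is approximable.* Coordinates and constants are approximable, and so are sums and products of approximable terms, by (5.2). Let $t$ be approximable. If its sign is $0$, then $1/t$ vanishes on members of both filters. The same holds for $t^{1/j}$ if the sign is $\le0$. In the remaining cases, by (5.2), $1/t$ and $t^{1/j}$ are approximated to any order by
$$\frac g{g^2+\rho^{L'}}\qquad\text{and}\qquad(g^2+\rho^{L'})^{1/(2j)},$$
where $L'$ is large and $g$ approximates $t$ within $\rho^{L'}$.

Finally, consider $\widetilde F(t_1,\dots,t_l)$, where the $t_j$ are approximable. If some $1-t_j^2$ has negative sign, this term vanishes on members of both filters. Otherwise, all $|t_j|\le1$ on members of both filters. Since $F$ is Lipschitz on the cube, the term is then approximated to any order by $F(\kappa(g_1,\rho^{L'}),\dots,\kappa(g_l,\rho^{L'}))$, where $g_j$ approximates $t_j$ within $\rho^{L'}$.

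By (4.1), the characteristic function of $A_1$ is a term. Its sign is $1$ along $\mathfrak F_1$ and $0$ along $\mathfrak F_2$, a contradiction. $\square$

For $p\in\Omega$, let $\mathcal R_p$ be the ring of functions $F\circ u$, identified when they agree near $p$, where $u$ is a bounded elementary mapping on $\mathbb R^m$ and $F$ is analytic near $u(p)$. Each $h\in\mathcal R_p$ has a limit $h(p)$. If $h_1,\dots,h_l\in\mathcal R_p$ and $G$ is analytic at $(h_1(p),\dots,h_l(p))$, then $G(h_1,\dots,h_l)\in\mathcal R_p$.

**Lemma 5.3.** (1) *Every elementary function on $\mathbb R^m$ belongs to $\mathcal R_p[1/\rho]$.*

(2) *If $f\in\mathcal R_p[1/\rho]$ and $a\in\mathbb N$, then $f=g+\rho^ah$ near $p$, where $g$ is elementary on $\mathbb R^m$ and $h\in\mathcal R_p$.*

(3) *If $f\in\mathcal R_p[1/\rho]$ is bounded near $p$, then $f\in\mathcal R_p$.*

*Proof.* (1) follows from Łojasiewicz's inequality.

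(2) Write $f=\rho^{-L}F(u)$. After an affine change of $u$, we can assume that $u(p)=0$ and that $F$ is analytic near $[-1,1]^l$. The function
$$\Phi(y,\delta)=F\big(\kappa(y_1,\delta),\dots,\kappa(y_l,\delta)\big)$$
is analytic near $\{0\}\times[0,\infty)$, and $\Phi(y,0)=F(y)$ for small $y$. So $F(y)=\Phi(y,\delta)+\delta\Psi(y,\delta)$, where $\Psi$ is analytic near $\{0\}\times[0,\infty)$. Take $g=\rho^{-L}\Phi(u,\rho^{L+a})$ and $h=\Psi(u,\rho^{L+a})$.

(3) By (2) with $a=0$, we can assume that $f$ is elementary on $\mathbb R^m$. Put $u=f/\sqrt{1+f^2}$. Then $|u(p)|<1$, so $f=u/\sqrt{1-u^2}\in\mathcal R_p$. $\square$

**Lemma 5.4.** *Let $K\subset U\subset\mathbb R^m$ be definable, with $K$ closed and $U$ open. Let $p$ lie in the closure of $K$ in $\Omega$. Then every function that is elementary on $U$ is defined near $p$ and belongs to $\mathcal R_p[1/\rho]$.*

*Proof.* Choose a closed definable set $K'\subset U$ whose interior contains $K$. By Lemma 5.1, all points near $p$ lie in $K'$. We argue by induction along a program. The coordinates and the steps (E1) cause no difficulty. In a step (E3), the arguments are bounded, so they belong to $\mathcal R_p$ by Lemma 5.3(3). Their limit at $p$ lies in the box, so the result belongs to $\mathcal R_p$.

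For (E2), let $f\in\mathcal R_p[1/\rho]$ be elementary and positive on $U$. By Łojasiewicz's inequality, $f\ge\rho^a$ on $K'$, for some $a$. Write $f=g+\rho^ah$ as in Lemma 5.3(2), with $|h|\le C$ near $p$. The function $g_1=(g^2+\rho^{2a})^{1/2}$ is positive and elementary on all of $\mathbb R^m$. Near $p$,
$$f\le|g|+C\rho^a\le(1+C)g_1,\qquad g_1\le|g|+\rho^a\le(2+C)f .$$
By Lemma 5.3(1) and (3), $f/g_1\in\mathcal R_p$, and its limit at $p$ is positive. Therefore $f^q=g_1^q\,(f/g_1)^q\in\mathcal R_p[1/\rho]$. $\square$

*Proof of Theorem 1.8.* By Corollary 4.5, $U$ is a finite union of open definable sets $U_i$ on which $f$ is elementary. Write $K=\bigcup K_i$, where $K_i\subset U_i$ is closed and definable.

Let $\overline K$ be the closure of $K$ in $\Omega$. Every $p\in\overline K$ lies in the closure of some $K_i$. Since $f$ is bounded, Lemmas 5.4 and 5.3(3) give $f\in\mathcal R_p$. This means that there are a bounded elementary mapping $u^p$ on $\mathbb R^m$ and an analytic function $F^p$ on an open neighbourhood $W^p$ of $u^p(p)$, such that $(u^p)^{-1}(W^p)\subset U$ and $f=F^p\circ u^p$ on this set.

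Finitely many of the open sets $\{p'\in\Omega:u^p(p')\in W^p\}$ cover $\overline K$. Let $u$ be the mapping formed by the corresponding $u^p$. Since $\overline{u(K)}=u(\overline K)$, every point of $\overline{u(K)}$ has one of its components in the corresponding $W^p$. Take for $W$ and $F$ the pull-backs of $W^p$ and $F^p$ by the projection to this component. $\square$

## References

[B] E. Bierstone, *Control of radii of convergence and extension of subanalytic functions*, Proc. Amer. Math. Soc. 132 (2004), 997–1003.

[BM1] E. Bierstone and P.D. Milman, *Semianalytic and subanalytic sets*, Publ. Math. IHÉS 67 (1988), 5–42.

[BM2] E. Bierstone and P.D. Milman, *Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant*, Invent. Math. 128 (1997), 207–302.

[BP] E. Bierstone and A. Parusiński, *Global smoothing of a subanalytic set*, Duke Math. J. 167 (2018); arXiv:1705.06331.

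[C] H. Cartan, *Variétés analytiques réelles et variétés analytiques complexes*, Bull. Soc. Math. France 85 (1957), 77–99.

[CRS] M. Coste, J.M. Ruiz and M. Shiota, *Global problems on Nash functions*, Rev. Mat. Complut. 17 (2004), 83–115.

[DD] J. Denef and L. van den Dries, *p-adic and real subanalytic sets*, Ann. of Math. 128 (1988), 79–138.

[DMM] L. van den Dries, A. Macintyre and D. Marker, *The elementary theory of restricted analytic fields with exponentiation*, Ann. of Math. 140 (1994), 183–205.

[DM1] L. van den Dries and C. Miller, *Extending Tamm's theorem*, Ann. Inst. Fourier 44 (1994), 1367–1395.

[DM2] L. van den Dries and C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996), 497–540.

[EH] P.M. Eakin and G.A. Harris, *When Φ(f) convergent implies f is convergent*, Math. Ann. 229 (1977), 201–210.

[EJP] M.J. Edmundo, G.O. Jones and N.J. Peatfield, *Sheaf cohomology in o-minimal structures*, J. Math. Log. 6 (2006), 163–179.

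[F] J. Frisch, *Points de platitude d'un morphisme d'espaces analytiques complexes*, Invent. Math. 4 (1967), 118–138.

[FS] M. Fujita and M. Shiota, *Rings of analytic functions definable in o-minimal structure*, J. Pure Appl. Algebra 182 (2003), 165–199.

[Go] R. Godement, *Topologie algébrique et théorie des faisceaux*, Hermann, Paris, 1958.

[Gr] H. Grauert, *On Levi's problem and the imbedding of real-analytic manifolds*, Ann. of Math. 68 (1958), 460–472.

[H] H. Hironaka, *Introduction to real-analytic sets and real-analytic maps*, Istituto Matematico "L. Tonelli", Pisa, 1973.

[Hu] J. Hubbard, *On the cohomology of Nash sheaves*, Topology 11 (1972), 265–270.

[Mo] T. Mostowski, *Some properties of the ring of Nash functions*, Ann. Scuola Norm. Sup. Pisa (4) 3 (1976), 245–266.

[R] M. Raynaud, *Géométrie analytique rigide d'après Tate, Kiehl, …*, Mém. Soc. Math. France 39–40 (1974), 319–327.

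[S] M. Shiota, *Nash manifolds*, Lecture Notes in Math. 1269, Springer, 1987.

[T] M. Tamm, *Subanalytic sets in the calculus of variation*, Acta Math. 146 (1981), 167–199.

[VV] A. Valette and G. Valette, *Efroymson's approximation theorem for globally subanalytic functions*, arXiv:1905.05703.

[W] J. Włodarczyk, *Resolution of singularities of analytic spaces*, Proceedings of the Gökova Geometry-Topology Conference 2008, 31–63.
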